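\documentclass[11pt]{article}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}
\usepackage{tikz}

\newcommand{\PLS}{\mathsf{PLS}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\gain}{\operatorname{gain}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{\bfseries Topological Thresholds for Computing Equilibria of Clustering Games:\\
Local Max-Cut is PLS-Complete at Degree Four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a clustering game, every node of a network picks a color and is rewarded for agreeing or disagreeing with its neighbors. Pure Nash equilibria exist when the rewards are split equally, and we ask on which networks they can be computed efficiently. The basic case is that of cut games, whose equilibria are the locally maximal cuts. For these games the problem is known to be polynomial at maximum degree three and $\PLS$-complete at maximum degree five. We prove that it is $\PLS$-complete at maximum degree four. This completes the answer to a question of Ackermann, R\"oglin and V\"ocking. The hardness persists on networks of large girth whose maximum subgraph density is arbitrarily close to one, whereas density at most one is easy. It also carries over to coordination games with three colors and individual preferences.
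\end{abstract}

\section{Introduction}

Clustering games describe networks whose members choose among a few alternatives and care about whether their neighbors choose alike. They include coordination games, party affiliation games and cut games. The model is local, so one expects the structure of the network to determine how these games behave.

Kleer and Sch\"afer \cite{KS20} confirmed this expectation for the inefficiency of equilibria. They bounded the Price of Anarchy in terms of two topological parameters, the maximum subgraph density $\rho(G)$ and the maximum degree $\Delta(G)$. They also characterized the rules for sharing rewards under which best-response dynamics converge. These results say how good an equilibrium is, and when one is reached eventually. They do not say whether an equilibrium can be found in reasonable time, by the players or by anyone else. On general networks this task is complete for the class $\PLS$ of polynomial local search problems \cite{SY91}, and it is therefore believed to be intractable.
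\begin{center}
\textit{We determine the exact values of $\Delta(G)$ and $\rho(G)$ at which\\ computing an equilibrium of a cut game becomes $\PLS$-complete.}
\end{center}

\noindent
For the degree this is an old problem, usually stated in terms of local search for Max-Cut. Poljak \cite{Pol95} proved that degree three is easy. Ackermann, R\"oglin and V\"ocking \cite{ARV08} asked for the smallest degree at which the problem is $\PLS$-complete. Els\"asser and Tscheuschner \cite{ET11} showed in 2011 that the answer is four or five, unless all of $\PLS$ can be solved in polynomial time. To the best of our knowledge, degree four has remained open since then. We show that the answer is four.

\subsection{Our Clustering Games}

We use the symmetric games of \cite{FF15,KS20} with the equal-split rule. The players are the nodes of a simple graph $G=(V,E)$. Each edge $e$ has a weight $w_e\ge0$ and is either a \emph{coordination} edge or an \emph{anti-coordination} edge. Player $i$ picks a color $s_i\in[c]=\{1,\dots,c\}$. A coordination edge is \emph{satisfied} when its endpoints have equal colors, and an anti-coordination edge is satisfied when they have different colors. Player $i$ receives half the weight of each satisfied edge at $i$, together with an \emph{individual preference} $q_i(s_i)\ge0$. An \emph{equilibrium} is a profile in which no player can increase her utility by changing her own color. All equilibria in this paper are pure.

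A \emph{coordination game} has only coordination edges. A \emph{cut game} has only anti-coordination edges, two colors and no individual preferences. Thus the equilibria of a cut game are the cuts whose weight cannot be increased by moving a single node. Finding such a cut is the problem known as \emph{Local Max-Cut}.

\subsection{Our Contributions}

Table~\ref{tab:overview} places our results next to the earlier ones.

\begin{table}[t]
\centering\small
\begin{tabular}{|l|l|l|}
\hline
\bf Game & \bf Network & \bf Computing an equilibrium\\
\hline\hline
cut game & $\Delta(G)\le3$ & polynomial \cite{Pol95}\\
cut game & $\Delta(G)\le4$ & $\PLS$-complete (Thm.~\ref{thm:main})\\
cut game & $\Delta(G)\le5$ & $\PLS$-complete \cite{ET11}\\
\hline
cut game & $\rho(G)\le1$ & polynomial\\
cut game & $\rho(G)\le1+\varepsilon$ and $\Delta(G)\le 4$ & $\PLS$-complete (Thm.~\ref{thm:main})\\
\hline
coordination, $c=2$, preferences & arbitrary & polynomial\\
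coordination, $c=3$, preferences & $\rho(G)\le1+\varepsilon$ and $\Delta(G)\le 4$ & $\PLS$-complete (Cor.~\ref{cor:coord})\\
\hline
\end{tabular}
\caption{Complexity of equilibria by network topology. Here $\varepsilon>0$ is any constant.}
\label{tab:overview}
\end{table}

\medskip\noindent
\textbf{1. The Degree Threshold.}
We prove that Local Max-Cut is $\PLS$-complete on graphs of maximum degree four (Theorem~\ref{thm:main}). The reduction starts from the circuit problem of Johnson, Papadimitriou and Yannakakis \cite{JPY88} and uses no other hardness result.

Earlier reductions evaluate a circuit with weights that fall geometrically from its inputs to its outputs. They use nodes of degree larger than four to let light signals change the heavy inputs, and to compare the values of two solutions. We perform the heavy computations with \emph{branching programs} instead. Only one path of such a program is active at a time, so the weights need to fall only by a tiny additive amount per step. The end of a rejecting path is then almost as heavy as its beginning. Feeding it back to the first node cancels the force that holds this node in place. As a result, a very light signal can withdraw a heavy computation that rejects, while a computation that accepts stays. We use one program for each binary digit of the objective, which removes the need to compare two solutions.

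\medskip\noindent
\textbf{2. The Density Threshold.}
If $\rho(G)\le1$, then each component has at most one cycle and the problem is easy. For every $\varepsilon>0$, our hard instances can be chosen to have $\rho(G)\le1+\varepsilon$ and girth at least $1/\varepsilon$. So the complexity jumps immediately above density one. By contrast, the Price of Anarchy bound of \cite{KS20} grows only linearly with $\rho(G)$.

\medskip\noindent
\textbf{3. Coordination Games.}
The same networks are hard for coordination games with three colors and individual preferences (Corollary~\ref{cor:coord}). With two colors, these games can be solved by a minimum cut computation on every network.

\subsection{Related Work}

The class $\PLS$ was introduced in \cite{JPY88}. Krentel \cite{Kre89} obtained complete satisfiability problems in which every variable occurs a bounded number of times. Sch\"affer and Yannakakis \cite{SY91} proved that Local Max-Cut is complete on general graphs. This problem is a common starting point for hardness results about potential games; see, e.g., \cite{FPT04,ARV08}. The closest result to ours is the reduction for degree five by Els\"asser and Tscheuschner \cite{ET11}.

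Degree four was studied by Monien and Tscheuschner \cite{MT10}. They constructed initial cuts from which every improving sequence is exponentially long. They also showed that computing the outcome of local search from a given initial cut is $\mathsf{PSPACE}$-complete. Michel and Scott \cite{MS23} gave a simpler exponential construction, and Heimann, Hoang and Hougardy \cite{HHH26} study exponential behavior for constraint problems with few occurrences per variable. Lower bounds of this kind concern a prescribed starting point. They leave room for an algorithm that finds some other equilibrium quickly. The complexity of \emph{mixed} equilibria is a separate question; for network coordination games it was recently settled in \cite{APY26}.

Our construction borrows two ideas from \cite{Kre89,SY91}. One is to force a circuit to compute correctly by decreasing the weights along it, which was done at degree four in \cite{MT10}. The other is to put a computation into a neutral state before changing its input. The withdrawal of a rejected computation is also in the spirit of Bennett's reversible computing \cite{Ben73}.

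\section{Preliminaries}

For a graph $G$, let $\Delta(G)$ be its maximum degree and let $\rho(G)=\max_{\emptyset\ne S\subseteq V}|E[S]|/|S|$, where $E[S]$ is the set of edges inside $S$. Numbers in the input are rational and written in binary. A unilateral deviation in a clustering game changes the utility of the deviating player by the same amount as the \emph{potential}
\begin{equation}\label{eq:potential}
\sum_{i\in V}q_i(s_i)+\frac12\sum_{e\text{ satisfied}}w_e .
\end{equation}
Hence the equilibria are the local maxima of \eqref{eq:potential}, and computing one is a problem in $\PLS$.

\subsection{Polynomial Local Search}

A \emph{$\PLS$-reduction} consists of two polynomial-time maps. The first turns an instance of one local search problem into an instance of another. The second turns solutions of the new instance into solutions of the old one, and it must send local optima to local optima.

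An instance of \textsc{Flip} is a Boolean circuit with $n$ inputs and $m$ outputs, whose gates have at most two inputs. For $b\in\{0,1\}^n$, let $\val(b)$ be the integer whose binary digits are the outputs on $b$, most significant digit first. The task is to find a string $b$ whose value cannot be increased by changing one bit.

\begin{theorem}[\cite{JPY88}]\label{thm:flip}
\textsc{Flip} is $\PLS$-complete.
\end{theorem}

Let $N(b)$ be a string of largest value among $b$ and its $n$ neighbors, with ties broken in a fixed order. Then $b$ is a local optimum if and only if $\val(N(b))\le\val(b)$. The \emph{transcript} of $b$ is the string that lists $b$ and the values of all gates on input $b$. The map from $b$ to the transcript of $N(b)$ has a circuit that can be constructed in polynomial time.

\subsection{Quadratic Systems}

It is convenient to work with polynomials and to pass to cuts at the end. A \emph{quadratic system} is a multilinear polynomial $\Phi$ of degree at most two, with integer coefficients, in variables that take the values $0$ and $1$. Two variables are \emph{neighbors} if their product has a nonzero coefficient. This defines the \emph{graph of $\Phi$}. A \emph{literal} is a variable $v$ or its complement $1-v$.

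A \emph{state} assigns a value to every variable. In a given state, put
\[
\gain(v)=\Phi|_{v=1}-\Phi|_{v=0}.
\]
The state is \emph{stable} if all variables of positive gain are $1$ and all variables of negative gain are $0$. A variable is \emph{balanced} if its gain averages to zero over all states.

Let $\ell\ge1$ be an integer. An \emph{$\ell$-thread} in a graph is a path on at least $\ell$ vertices, each of which has degree at most two in the graph. We call a graph \emph{$\ell$-thin} if it can be turned into a forest by repeatedly deleting the vertices of an $\ell$-thread of the current graph. This is a variant of the standard notion of path-degeneracy.

\begin{lemma}\label{lem:thin}
An $\ell$-thin graph $G$ has girth at least $\ell$ and satisfies $\rho(G)\le1+1/\ell$.
\end{lemma}

\begin{proof}
Both claims hold for forests. We use induction on the number of deletions. Let $P$ be the first thread that is deleted. A cycle that meets $P$ contains all of $P$, which gives the bound on the girth. For $S\subseteq V$, the number of edges of $E[S]$ that meet $P$ is at most $|P|+1$ if $P\subseteq S$, and at most $|P\cap S|$ otherwise. In both cases it is at most $(1+1/\ell)|P\cap S|$, which gives the bound on the density.
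\end{proof}

\begin{lemma}[From systems to cut games]\label{lem:convert}
Suppose that a quadratic system $\Phi$ has the following properties.
\begin{enumerate}[{\rm(Q1)}]
\item Every variable has at most three neighbors, or has four neighbors and is balanced.
\item There is a labeling $\chi$ of the variables by $0$ and $1$ such that neighbors $u,v$ have different labels if and only if the coefficient $J_{uv}$ of $uv$ is positive.
\item The graph of $\Phi$ is $\ell$-thin.
\end{enumerate}
Then, for fixed $\ell$, one can construct in polynomial time a cut game on an $\ell$-thin graph of maximum degree at most four, together with a map that sends its equilibria to stable states of $\Phi$.
\end{lemma}

\begin{proof}
We write the two colors as $\pm1$. Substituting $\sigma_v=(-1)^{\chi(v)}(2v-1)$ and using (Q2) gives
\begin{equation}\label{eq:spins}
4\Phi=\text{const}-\sum_{\{u,v\}}|J_{uv}|\,\sigma_u\sigma_v+\sum_v h_v\sigma_v
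\end{equation}
for suitable integers $h_v$. Here $h_v=0$ exactly when $v$ is balanced. Start with the graph of $\Phi$ and give the edge $\{u,v\}$ weight $|J_{uv}|$.

To produce the linear terms, we add a tree of players whose colors are forced. Take a new path $y_0,y_1,y_2,\dots$ with one vertex $y_i$, $i\ge1$, for each unbalanced variable $v$. Attach to $y_i$ a \emph{leg}, that is, a path of $\ell$ or $\ell+1$ further vertices. The new vertices form a tree, which we root at $y_0$. Choose the length of the leg so that the depth $j$ of its last vertex satisfies $(-1)^j=-\operatorname{sign}(h_v)$. Join this last vertex to $v$ by an edge of weight $|h_v|$. Finally, give the tree edge above a vertex of depth $j$ the weight $W3^{-j}$. Choose $W$ so that all these weights are integers larger than $\max_v|h_v|$.

At each tree vertex other than $y_0$, the edge to the parent outweighs all other edges together. So all tree edges are cut in an equilibrium. After exchanging the two colors if necessary, $y_0$ has color $1$. Then the leg of $v$ ends in a vertex of color $-\operatorname{sign}(h_v)$. With the colors on the tree fixed in this way, twice the weight of the cut equals \eqref{eq:spins} up to an additive constant. Hence an equilibrium yields a stable state.

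The maximum degree is at most four by (Q1). The legs are $\ell$-threads, and deleting them leaves the graph of $\Phi$ and a separate path. So the graph is $\ell$-thin by (Q3).
\end{proof}

\section{Hardness at Degree Four}

This section proves our main result.

\begin{theorem}[Degree and density threshold]\label{thm:main}
Let $\ell\ge1$ be a fixed integer. Computing an equilibrium of a cut game is $\PLS$-complete on networks $G$ with
\[
\Delta(G)\le4,\qquad \rho(G)\le1+1/\ell,\qquad\text{and girth at least }\ell .
\]
\end{theorem}

Given an instance of \textsc{Flip}, we build a quadratic system that satisfies (Q1)--(Q3) and whose stable states reveal local optima. The system has $m$ \emph{levels}, one for each output. Level $k$ has a variable $a_k$, called its \emph{digit}. It also has a \emph{register} $X^k$, which is a string of variables as long as a transcript. We say that level $k$ \emph{accepts} a string $X$ if
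\begin{equation}\label{eq:accept}
\text{$X$ is the transcript of a string whose value begins with the digits $a_1,\dots,a_{k-1},1$.}
\end{equation}
In a stable state, $a_k$ will be $1$ exactly when level $k$ accepts its register. A light circuit looks at the last accepted register and computes a best neighbor of the solution stored there. It offers the transcript of this neighbor to all levels. Every level with $a_k=0$ will be forced to hold the offered transcript. If the neighbor were an improvement, one of these levels would accept it.

\subsection{The Construction}

We first describe the variables and the connections between them (Steps 1--4), and then the polynomial (Step 5).

\medskip\noindent
\textbf{Step 1: Programs.}
Condition \eqref{eq:accept} for $X^k$ is a conjunction of polynomially many conditions on at most three bits each. We check them one after another by decision trees, and reject as soon as one fails. This gives a branching program of polynomial size. We write it as an acyclic digraph, the \emph{program} of level $k$. Its nodes are variables of the system, of the following kinds.
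\begin{itemize}
\item The only source is the \emph{switch} $z_k$. It has one child, the \emph{probe} $\pi_k$, which in turn has one child.
\item A \emph{query} has one parent and two children. It asks for a bit $\beta$, which is either a bit of $X^k$ or a digit $a_j$ with $j<k$.
\item The two children of a query are \emph{guards}, labeled by the literals $\beta$ and $1-\beta$. A guard has one parent and one child.
\item A \emph{merge} has two parents and one child. Merges are used to join paths.
\item There are two sinks, each with one parent: the digit $a_k$ and the \emph{rejecting sink}.
\end{itemize}
The \emph{computation path} starts at $z_k$ and moves from each query to the guard whose label is true. It ends in $a_k$ if level $k$ accepts $X^k$, and in the rejecting sink otherwise. Besides the arcs of the program, we add a \emph{return connection} from the rejecting sink to $z_k$.

\medskip\noindent
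\textbf{Step 2: Lines.}
Let $x$ be a bit of $X^k$, and suppose that $q-1$ queries ask for $x$. Put $d=\ell+1$. We attach two paths of new variables to $x$, as in Figure~\ref{fig:lines}:
\[
\text{the \emph{line of $x$}: } t_1,\dots,t_{qd},\qquad\qquad
\text{the \emph{line of $1-x$}: } f_0,f_1,\dots,f_{qd}.
\]
The \emph{predecessor} $t^-$ of a line node $t$ is the previous node on its line. For the first nodes we set $t_1^-=x$ and $f_0^-=1-x$.

For $1\le i<q$, consider the $i$-th query for $x$. Its guard labeled $x$ is attached to $t_{id}$, and its guard labeled $1-x$ is attached to $f_{id}$. To each of $t_{qd}$ and $f_{qd}$ we attach a new variable, called a \emph{tap}. The guards and the tap attached to a line are its \emph{readers}. For a line node $t$, let $n_t$ be the number of readers attached to $t$ or to later nodes of its line. Note that $n_{t_1}=n_{f_0}=q$.

\begin{figure}[t]
\centering
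\begin{tikzpicture}[v/.style={circle,draw,inner sep=0pt,minimum size=6.5mm,font=\footnotesize},
 b/.style={rectangle,draw,inner sep=3pt,font=\footnotesize}]
\node[v] (x) at (0,0) {$x$};
\foreach \i in {1,2,3,4} {\node[v] (t\i) at (1.4+1.4*\i,2) {$t_{\i}$};}
\foreach \i in {0,1,2,3,4} {\node[v] (f\i) at (1.4+1.4*\i,-2) {$f_{\i}$};}
\node[b] (g1) at (4.2,1) {guard $x$};
\node[b] (qq) at (4.2,0) {query};
\node[b] (g0) at (4.2,-1) {guard $1-x$};
\node[b] (p1) at (7,1) {tap};
\node[b] (p0) at (7,-1) {tap};
\draw (x)--(t1)--(t2)--(t3)--(t4)--(p1);
\draw[dashed] (x)--(f0);
\draw (f0)--(f1)--(f2)--(f3)--(f4)--(p0);
\draw (t2)--(g1)--(qq)--(g0)--(f2);
\end{tikzpicture}
\caption{A register bit with its lines and readers, for $q=d=2$. Only the rigid connections are drawn. The dashed one has a negative coefficient, and the others have positive coefficients.}
\label{fig:lines}
\end{figure}

\medskip\noindent
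\textbf{Step 3: Circuits.}
Next we add Boolean circuits whose gates are variables of the system. A \emph{copy gate} has one input literal and feeds at most two variables. An \emph{AND gate} has two input literals and feeds at most one variable. Since inputs may be complemented, any circuit can be put in this form with a linear increase in size. Each register bit, switch and line node receives one \emph{control signal} from a gate.
\begin{itemize}
\item For each $k$, the circuit $\cD_k$ reads $a_k$ and distributes the values $a_k$ and $1-a_k$. Every guard labeled $a_k$ or $1-a_k$, necessarily in a later level, is attached to a gate of $\cD_k$ that carries its label. Every tap of level $k$ receives $a_k$ from a gate of $\cD_k$.

\item The circuit $\cT$ reads the digits, through the circuits $\cD_k$, and it reads the taps. If all digits are $0$, it sets $b=0^n$. Otherwise it finds the largest $j$ with $a_j=1$, and it takes $b$ from the taps on the lines of the first $n$ bits of $X^j$. It outputs the transcript $Y$ of $N(b)$. In every level, the $i$-th bit of $Y$ is the control signal of the $i$-th register bit.

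\item The circuit $\cE$ reads $Y$ and all register bits. For each $k$, it computes the control signal of $z_k$, which is $1$ exactly when $X^k=Y$. It also passes copies of the register bits on to $\cL$.

\item The circuit $\cL$ reads the probes and these copies. For each node on the line of a literal $\lambda$ in level $k$, it computes the control signal $\pi_k\wedge\lambda$.
\end{itemize}
Each digit, probe and register bit is read directly by just one gate, which is a copy gate. Each tap feeds at most one gate.

\medskip\noindent
\textbf{Step 4: Wires.}
Three kinds of connections are called \emph{rigid}: those between a line node and its predecessor, those between a line node and its reader, and those between a query and its guards. We subdivide every other connection by $\ell$ or $\ell+1$ new variables, which form a \emph{wire}. The choice between the two lengths is made in the proof of Lemma~\ref{lem:topology}.

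On an arc of a program, the new variables are program nodes with one parent and one child. On a return connection they are again program nodes, which prolong the rejecting path. We call the last of these $r_k$. It is joined to $z_k$, but we do not count $z_k$ as its child, so the program stays acyclic.

Every remaining connection starts or ends at a gate, and its new variables are copy gates that pass the transmitted literal along. They belong to the circuit in which the connection starts if it starts at a gate, and otherwise to the circuit in which it ends.

\medskip\noindent
\textbf{Step 5: The polynomial.}
Let $M$ be the total number of variables and put $B=10M$. Each gate or tap $g$ has a parameter $\mu_g$. There are further parameters $H_1,\dots,H_m$, $c_1,c_2,c_3$ and $\delta$. We arrange them in the list
\begin{equation}\label{eq:list}
H_1,\ \cD_1,\ H_2,\ \cD_2,\ \dots,\ H_m,\ \cD_m,\ \text{taps},\ \cT,\ c_1,\ \cE,\ c_2,\ \delta,\ \cL,\ c_3 .
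\end{equation}
Here ``taps'' stands for the parameters of all taps. The name of a circuit stands for the parameters of its gates, in topological order. The last entry of the list is $1$, and every other entry is $B$ times the next one.

Fix a level $k$. Number its program nodes other than $z_k$ as $v_1,\dots,v_p$ in topological order, so that $v_1$ is the child of $z_k$. Put
\[
w_i=H_k-2i\delta\qquad(1\le i\le p+1).
\]
We have $2(p+1)\delta\le 2M\delta=c_2/5$. Therefore
\begin{equation}\label{eq:drop}
w_1-w_{p+1}<c_2\qquad\text{and}\qquad 0.9H_k\le w_i\le H_k .
\end{equation}

For a variable $v$ and a literal $\lambda$, write $[v=\lambda]=v\lambda+(1-v)(1-\lambda)$. The polynomial $\Phi$ is the sum of the following terms, where $k$ denotes the level of the variable in question.
\begin{center}\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|}
\hline
\bf For each & \bf Term\\
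\hline\hline
copy gate $g$ with input $\lambda$ & $\mu_g\,[g=\lambda]$\\
AND gate $g$ with inputs $\lambda,\lambda'$ & $\mu_g\, g\,(2\lambda+2\lambda'-3)$\\
tap $g$ that receives $a_k$ from the gate $\gamma$ & $\mu_g\,[g=\gamma]$\\
\hline
register bit $x$ with control signal $\gamma$ & $c_1\,[x=\gamma]$\\
switch $z_k$ with control signal $\gamma$ & $c_2\,[z_k=\gamma]$\\
line node $t$ with control signal $\gamma$ & $c_3\,[t=\gamma]$\\
\hline
line node $t$ & $-3H_k\,n_t\; t\,(1-t^-)$\\
guard or tap $s$, attached to the line node or gate $u$ & $-3H_k\; s\,(1-u)$\\
\hline
program node $v_i\ne a_k$ whose parents have sum $P$ & $v_i\,(w_iP-w_i+\delta)$\\
digit $v_i=a_k$ with parent $P$ & $v_i\,(w_iP-H_k/2)$\\
level $k$ (return term) & $w_{p+1}\,r_k\,(1-z_k)$\\
\hline
\end{tabular}
\end{center}
A tap is \emph{attached} only to its line node; the gate $\gamma$ enters only through the term $\mu_g[g=\gamma]$. All coefficients are integers of polynomial length, and $\Phi$ can be written down in polynomial time. The edges of its graph are the rigid connections and the edges along the wires.

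We record three gains for later use. Let $t$ be a line node with successor $t^+$, reader $s$ and control signal $\gamma$. Then
\begin{equation}\label{eq:line}
\gain(t)=-3H_k n_t(1-t^-)+3H_k\,(n_{t^+}t^++s)+c_3(2\gamma-1),
\end{equation}
where a missing successor or reader contributes nothing. By the definition of $n_t$, the largest possible value of $n_{t^+}t^++s$ is exactly $n_t$. Let $x$ be a register bit with control signal $\gamma$ that is read by the copy gate $g$. Then
\begin{equation}\label{eq:bit}
\gain(x)=3H_kq\,(t_1-f_0)+c_1(2\gamma-1)\pm\mu_g(2g-1).
\end{equation}
The sign is fixed, and it depends on whether $g$ reads $x$ or $1-x$. Moreover $\mu_g<c_1$, since $g$ belongs to $\cE$. Finally, a switch with control signal $\gamma$ has
\begin{equation}\label{eq:switch}
\gain(z_k)=w_1v_1-w_{p+1}r_k+c_2(2\gamma-1).
\end{equation}

\subsection{Topology of the System}

\begin{lemma}\label{lem:topology}
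The lengths of the wires can be chosen, in polynomial time, so that $\Phi$ satisfies {\rm(Q1)--(Q3)}.
\end{lemma}

\begin{proof}
(Q1). The neighbors of each kind of variable are as follows.
\begin{center}\small
\begin{tabular}{|l|l|c|}
\hline
\bf Variable & \bf Neighbors & \bf At most\\
\hline\hline
gate & its inputs and the variables it feeds & 3\\
tap & a line node, an input gate, the gate it feeds & 3\\
switch & $v_1$, $r_k$, its control signal & 3\\
probe, digit & parent, child (if any), the gate that reads it & 3\\
guard & parent, child, the variable it is attached to & 3\\
other program node & parents and children (and $z_k$, for $r_k$) & 3\\
line node & predecessor, successor, reader, control signal & 4\\
register bit & $t_1$, $f_0$, control signal, the gate that reads it & 4\\
\hline
\end{tabular}
\end{center}
The average of \eqref{eq:line} over all states is $-\frac32H_kn_t+\frac32H_kn_t=0$. The average of \eqref{eq:bit} is also $0$. So line nodes and register bits are balanced.

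(Q2). The sign of the coefficient of an edge does not depend on the values of the parameters. It is negative for an edge into a gate with a complemented input, for an edge $\{x,f_0\}$, and for an edge $\{r_k,z_k\}$. All other coefficients are positive.

First consider the variables outside the wires, with only the rigid connections. A component of this graph is a single variable, or a query for a digit with its two guards, or the graph belonging to a register bit $x$ as in Figure~\ref{fig:lines}. The first two kinds are trees and can be labeled as required. For the third kind, put
\[
\chi(x)=\chi(f_0)=0\qquad\text{and}\qquad\chi(t_i)=\chi(f_i)=i\bmod2\quad(i\ge1).
\]
Give each reader the label opposite to that of its line node. The two guards of a query then have the same label, and the query receives the other one.

Now consider a wire, whose two ends are already labeled. Starting from one end, the signs of its edges force all labels along it. Adding a variable to the wire adds one positive edge, which changes the label forced at the other end. So exactly one of the two lengths is consistent, and we choose it.

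(Q3). Each wire is an $\ell$-thread. Deleting all wires leaves the components described above. In the component of a register bit, the nodes $t_{(i-1)d+1},\dots,t_{id-1}$ now form an $\ell$-thread for each $i\in[q]$. Deleting these threads leaves a forest.
\end{proof}

\subsection{Stable States}

For the rest of this section, fix an arbitrary stable state of $\Phi$. We examine the circuits, the lines and the programs, in this order.

\begin{lemma}[Gates]\label{lem:gates}
Every gate has the value prescribed by its inputs. A tap of level $k$ that is attached to the line node $t$ has value $t\wedge a_k$.
\end{lemma}

\begin{proof}
The term of a gate $g$ contributes at least $\mu_g$ to $\gain(g)$ if the prescribed value is $1$, and at most $-\mu_g$ if it is $0$. The gate occurs in at most two other terms, one for each variable that it feeds. Each of these terms has a parameter that comes after $\mu_g$ in \eqref{eq:list}. In particular, a gate of $\cD_j$ is attached only to guards of levels $k>j$, and $H_k$ comes after $\cD_j$. Hence each of these terms contributes at most $3\mu_g/B$ in absolute value. Since $6/B<1$, the gate's own term determines the sign of its gain.

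Let $g$ be a tap of level $k$. By the first part, its input gate has value $a_k$. If $t=1$, the term $-3H_kg(1-t)$ vanishes, and the same argument gives $g=a_k$. If $t=0$, then $\gain(g)\le2\mu_g-3H_k<0$, so $g=0$.
\end{proof}

Thus all circuits compute correctly from the values that they read, and all copies of a signal agree. In particular, the string $Y$ is well defined.

\begin{lemma}[Lines]\label{lem:lines}
Consider the line of a literal $\lambda$ in level $k$.
\begin{enumerate}[{\rm(i)}]
\item If $\lambda=0$, then all its nodes are $0$.
\item If $\lambda=1$ and $\pi_k=1$, then all its nodes are $1$.
\item If $\pi_k=0$ and all its readers are $0$, then all its nodes are $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every node of the line has control signal $\gamma=\pi_k\wedge\lambda$, and the predecessor of the first node is $\lambda$. We use \eqref{eq:line}.

In (i) we have $\gamma=0$. A node with $t^-=0$ has gain at most $-3H_kn_t+3H_kn_t-c_3<0$, whatever the values of its successor and its reader. The claim follows by induction along the line.

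In (ii) we have $\gamma=1$. A node with $t^-=1$ has gain at least $c_3>0$, and induction applies again.

In (iii) we have $\gamma=0$. If some node were $1$, then the last such node would have gain at most $-c_3<0$, contrary to stability.
\end{proof}

Call a guard \emph{closed} if the variable to which it is attached is $0$.

\begin{lemma}[Programs]\label{lem:programs}
A program node other than the switch is $1$ if and only if it has a parent of value $1$ and is not a closed guard.
\end{lemma}

\begin{proof}
A guard has one parent and one child. So a closed guard of level $k$ has gain at most $\delta+H_k-3H_k<0$, and it is $0$.

At least one of the two guards of every query is closed. This follows from Lemma~\ref{lem:lines}(i) if the query asks for a register bit, and from Lemma~\ref{lem:gates} if it asks for a digit. Since only queries have two children, \emph{every program node has at most one child of value $1$}.

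Let $v_i\ne a_k$ be a node that is not a closed guard, and let $P$ be the sum of its parents. The terms of its children contribute between $0$ and $w_{i+1}=w_i-2\delta$ to its gain, because the children come later in the numbering and at most one of them is $1$. If $v_i=r_k$, then there are no children, and the return term contributes an amount in the same range. If $v_i$ is a guard, then its attachment term vanishes. If $v_i$ is the probe, then the gate of $\cL$ that reads it contributes at most $\delta/B$ in absolute value. No other term contains $v_i$, apart from its own. Consequently,
\begin{align*}
P\ge1&\quad\Longrightarrow\quad\gain(v_i)\ge\delta-\delta/B>0,\\
P=0&\quad\Longrightarrow\quad\gain(v_i)\le(-w_i+\delta)+(w_i-2\delta)+\delta/B<0 .
\end{align*}

Finally, let $v_i=a_k$. It is read by a gate of $\cD_k$, so its gain differs from $w_iP-H_k/2$ by at most $H_k/B$. By \eqref{eq:drop}, the gain is positive if $P=1$ and negative if $P=0$.
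\end{proof}

The next lemma is where the return term is used.

\begin{lemma}[Levels]\label{lem:levels}
The following statements hold for every level $k$.
\begin{enumerate}[{\rm(i)}]
\item Every line node of level $k$ equals the literal of its line.
\item We have $a_k=1$ if and only if level $k$ accepts $X^k$.
\item If $a_k=0$, then $X^k=Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $z_k=1$. Suppose that $z_k=0$. By Lemma~\ref{lem:programs}, all program nodes of the level are $0$. This includes the probe, the digit and all guards. The taps of the level are then $0$ by Lemma~\ref{lem:gates}, and so all its line nodes are $0$ by Lemma~\ref{lem:lines}(iii). Now \eqref{eq:bit} shows that every register bit equals its control signal, that is, $X^k=Y$. Hence the control signal of $z_k$ is $1$. Since $v_1=r_k=0$, equation \eqref{eq:switch} gives $\gain(z_k)=c_2>0$. This contradicts stability.

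So $z_k=1$, and $\pi_k=1$ by Lemma~\ref{lem:programs}. Statement (i) follows from Lemma~\ref{lem:lines}(i) and (ii). Together with Lemma~\ref{lem:gates}, it shows that a guard is closed exactly when its label is false. By Lemma~\ref{lem:programs}, the program nodes of value $1$ are then precisely the nodes on the computation path. This proves (ii).

If $a_k=0$, the computation path runs from $v_1$ to $r_k$, so $v_1=r_k=1$. Let $\gamma$ be the control signal of $z_k$. Stability and \eqref{eq:switch} give
\[
0\le\gain(z_k)=w_1-w_{p+1}+c_2(2\gamma-1).
\]
As $w_1-w_{p+1}<c_2$ by \eqref{eq:drop}, we must have $\gamma=1$. This means that $X^k=Y$, which proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The problem lies in $\PLS$ by \eqref{eq:potential}. By Theorem~\ref{thm:flip} and Lemmas~\ref{lem:thin}, \ref{lem:convert} and~\ref{lem:topology}, it remains to extract a local optimum of the \textsc{Flip} instance from any stable state of $\Phi$.

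If all digits are $0$, let $b=0^n$. Otherwise, let $j$ be the largest index with $a_j=1$, and let $b$ consist of the first $n$ bits of $X^j$. By Lemmas~\ref{lem:gates} and~\ref{lem:levels}(i), the tap on the line of a bit $x$ of $X^j$ has value $x$. So $b$ is the string used by the circuit $\cT$, and $Y$ is the transcript of $N(b)$.

Let $A$ be the integer with binary digits $a_1,\dots,a_m$. We claim that $\val(b)\ge A$. This is clear if $A=0$. Otherwise level $j$ accepts $X^j$, by Lemma~\ref{lem:levels}(ii). Then $\val(b)$ begins with the digits $a_1,\dots,a_j$, while all later digits of $A$ are $0$. The claim follows.

Suppose that $\val(N(b))>\val(b)$. Then $\val(N(b))>A$. Let $k$ be the first position at which the digits of these two numbers differ. Then $a_k=0$, and $\val(N(b))$ begins with $a_1,\dots,a_{k-1},1$. Hence level $k$ accepts $Y$. But $X^k=Y$ by Lemma~\ref{lem:levels}(iii), so $a_k=1$ by Lemma~\ref{lem:levels}(ii). This contradiction shows that $b$ is a local optimum.
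\end{proof}

\section{Consequences for Cut Games and Coordination Games}

\subsection{Cut Games}

Theorem~\ref{thm:main} completes the classification of cut games by each of the two parameters.

\begin{corollary}[Topological dichotomies]\label{cor:dichotomy}
Consider the problem of computing an equilibrium of a cut game.
\begin{enumerate}[{\rm(i)}]
\item On networks with $\Delta(G)\le\Delta$, it is solvable in polynomial time if $\Delta\le3$. For every fixed $\Delta\ge4$ it is $\PLS$-complete, even on $\Delta$-regular networks.
\item On networks with $\rho(G)\le\rho$, it is solvable in polynomial time if $\rho\le1$. For every fixed $\rho>1$ it is $\PLS$-complete.
\end{enumerate}
\end{corollary}

\begin{proof}
For $\Delta\le3$, every sequence of improving moves has length $O(|V|^2)$ \cite{Pol95}. If $\rho(G)\le1$, then each component has at most one cycle. A maximum cut is obtained by cutting all edges except one lightest edge of each odd cycle. The hardness in (ii) is part of Theorem~\ref{thm:main}.

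For regular networks, start with an instance from Theorem~\ref{thm:main} with integer weights, and multiply the weights by $\Delta+1$. Take two copies of the graph, and join the two copies of each vertex of degree less than $\Delta$ by an edge of weight $1$. After at most $\Delta$ repetitions the graph is $\Delta$-regular. An improving move in the original copy gains at least $\Delta+1$ on the old edges and loses at most $\Delta$ on the new ones. So every equilibrium restricts to an equilibrium of the original game.
\end{proof}

\subsection{Coordination Games}

We now turn to games without anti-coordination edges. With two colors, the potential \eqref{eq:potential} can be maximized by a minimum cut computation. A third color makes the problem hard on the same networks as before.

\begin{corollary}[Three-color coordination games]\label{cor:coord}
Let $\ell\ge3$ be a fixed integer. Computing an equilibrium of a coordination game with three colors and individual preferences is $\PLS$-complete on networks with $\Delta(G)\le4$, $\rho(G)\le1+1/\ell$ and girth at least $\ell$.
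\end{corollary}

\begin{proof}
Take a cut game $(G,w)$ from Theorem~\ref{thm:main}. Since $\rho(G)<3/2$, every subgraph has a vertex of degree at most two. So we can compute a proper coloring $\kappa:V\to\mathbb{Z}_3$. We define a coordination game on $G$ with color set $\mathbb{Z}_3$ and edge weights $4w$. Two colors are \emph{admissible} for player $i$: the color $\kappa(i)$, which we encode as $\sigma_i=1$, and the color $\kappa(i)+1$, which we encode as $\sigma_i=-1$.

Every edge can be written as $e=\{i,j\}$ with $\kappa(j)=\kappa(i)+1$. Under admissible colors, it is satisfied exactly when $\sigma_i=-1$ and $\sigma_j=1$. Its contribution to \eqref{eq:potential} is therefore
\[
\frac{w_e}{2}(1-\sigma_i)(1+\sigma_j)=\frac{w_e}{2}(1-\sigma_i\sigma_j)+\frac{w_e}{2}(\sigma_j-\sigma_i).
\]
Summed over all edges, this is the weight of the cut $\sigma$ plus a linear function $\sum_i g_i\sigma_i$. Give player $i$ the preference $K-g_i\sigma_i$ for her admissible color $\sigma_i$, and the preference $0$ for her third color. For $K=1+3\sum_ew_e$, all preferences are nonnegative and the third color is never a best response. On admissible profiles, the potential equals the weight of the cut plus a constant. Hence every equilibrium yields a locally maximal cut of $(G,w)$.
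\end{proof}

\begin{remark}
Our reduction does not settle two-color clustering games with individual preferences on networks of maximum degree three. Preferences can replace the legs in Lemma~\ref{lem:convert}, but the register bits and the line nodes with readers would still have up to four neighbors.
\end{remark}

\end{document}
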